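\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{que}{Question}

\newcommand\form[1]{\langle #1\rangle}
\newcommand\Z{\mathbb{Z}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\PMod{\operatorname{PMod}}
\newcommand\Tw{\operatorname{Tw}}
\newcommand\crs{\operatorname{crs}}
\newcommand\Stab{\operatorname{Stab}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\lk{\operatorname{Lk}}
\newcommand\mC{\mathcal{C}}
\newcommand\mF{\mathcal{F}}
\newcommand\mG{\mathcal{G}}
\newcommand\mK{\mathcal{K}}

\begin{document}

\title{Normal right-angled Artin subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a surface of complexity at least two. We show that every normal right-angled Artin subgroup of $\Mod(S)$ is a free product of a free group and of groups $F\times\Z$, $F\times F'$ and $F\times F'\times\Z$, with $F$ and $F'$ nonabelian free. This proves a conjecture of Clay, Mangahas and Margalit up to the ranks and multiplicities of the factors. For closed surfaces of genus at least four, we prove the conjecture up to a free group of finite rank. We also disprove the dichotomy for normal subgroups conjectured by Brendle and Margalit.
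\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the main results}
Let $S=S_{g,n}$ be a connected orientable surface with genus $g$, with $n$ punctures, and with complexity $\xi(S)=3g-3+n$. We write $\Mod(S)$, $\PMod(S)$ and $\Mod^\pm(S)$ for its mapping class group and for the pure and extended versions, and $\mC(S)$ for its curve graph. The \emph{right-angled Artin group} $A(\Gamma)$ is generated by the vertices of a simplicial graph $\Gamma$, subject to the relations that adjacent vertices commute. We allow $\Gamma$ to be infinite.

Right-angled Artin subgroups of $\Mod(S)$ are plentiful. Koberda~\cite{Koberda} showed that for every finite induced subgraph $\Gamma$ of $\mC(S)$, high powers of the corresponding Dehn twists generate $A(\Gamma)$. Kim and Koberda~\cite{KK} showed that there are still more examples when $\xi(S)>3$. In this article we ask which right-angled Artin groups occur as \emph{normal} subgroups. The free group $F_\infty$ of infinite rank does~\cite{DGO}. Clay, Mangahas and Margalit constructed the first non-free examples and predicted that there are no others.

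\begin{conj}[\cite{CMM}, Conjecture 1.3]
A nontrivial normal right-angled Artin subgroup of $\Mod(S)$ is isomorphic to a free product of groups from the list
\[
F_\infty,\quad \mathop{\ast}_\infty(F_\infty\times\Z),\quad
\mathop{\ast}_\infty(F_\infty\times F_\infty),\quad
\mathop{\ast}_\infty(F_\infty\times F_\infty\times\Z).
\]
\end{conj}

Our main result establishes the predicted structure. A \emph{bisection} is a multicurve whose complement has exactly two components, called its \emph{sides}, such that each of its curves is adjacent to both sides.

\begin{thm}\label{t:main}
Let $\xi(S)\ge2$, and let $N$ be a normal subgroup of $\Mod(S)$ which is a right-angled Artin group. Then $N$ is a free product of a free group and of groups of the form
\[
F\times\Z,\qquad F\times F',\qquad F\times F'\times\Z,
\]
where $F$ and $F'$ are nonabelian free groups. Each of these direct products is the stabilizer in $N$ of a bisection. The same conclusions hold if $N$ is merely commensurated by $\PMod(S)$.
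\end{thm}

In particular, $N$ has cohomological dimension at most three, whatever the surface. The last sentence of the theorem covers the normal subgroups of $\PMod(S)$ and their subgroups of finite index. The proof also decides when Koberda's theorem survives for invariant subgraphs of the curve graph.

\begin{cor}\label{c:twists}
Let $\xi(S)\ge2$, and let $X$ be a $\Mod(S)$--invariant induced subgraph of $\mC(S)$. The $k$th powers of the Dehn twists about the vertices of $X$ generate a right-angled Artin group for some $k\ge1$ if and only if $X$ has no edges.
\end{cor}

Beyond Theorem~\ref{t:main}, the conjecture asserts that all the ranks and multiplicities are infinite. For closed surfaces we prove this with one exception.

\begin{thm}\label{t:closed}
Let $S$ be closed of genus $g\ge4$, and let $N$ be a nontrivial normal right-angled Artin subgroup of $\Mod(S)$. Then $N\cong N_1\ast F_r$, where $0\le r<\infty$ and $N_1$ is the free product of one or more of the groups
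\[
F_\infty,\qquad \mathop{\ast}_\infty(F_\infty\times F_\infty),\qquad
\mathop{\ast}_\infty(F_\infty\times F_\infty\times\Z).
\]
The last group occurs only if $g$ is even.
\end{thm}

The conjecture predicts $r=0$, and we do not prove this. See Section~\ref{s:remarks}.

Brendle and Margalit conjectured that for closed $S$, a normal subgroup of $\Mod^\pm(S)$ either has automorphism group $\Mod^\pm(S)$ or contains a right-angled Artin group with finite index \cite[Conjecture 1.6]{BM}. Theorem~\ref{t:main} leads to counterexamples.

\begin{thm}\label{t:dich}
Let $S$ be closed of genus $g\ge4$. There is a normal subgroup $N$ of $\Mod^\pm(S)$ such that $\Aut(N)$ is uncountable and no finite-index subgroup of $N$ is a right-angled Artin group.
\end{thm}

\subsection{Notes and references}
The closest earlier result is due to Brendle and Margalit.

\begin{thm}[\cite{BM}, Corollary 1.4]\label{t:BM}
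Let $S$ be closed of genus $g$. Suppose that a normal subgroup $N$ of $\Mod(S)$ has a nontrivial pure element whose support lies nonperipherally in a subsurface with connected boundary and genus less than $g/3$. Then $N$ is not commensurable to a right-angled Artin group.
\end{thm}

They prove this by computing the abstract commensurator of $N$. This obstruction goes back to Clay, Leininger and Margalit~\cite{CLM}, and McLeay~\cite{McLeay} extended the computation to punctured surfaces, again assuming small supports. Theorem~\ref{t:BM} gives the cases of Corollary~\ref{c:twists} in which $S$ is closed and $X$ contains a sufficiently small curve. For suitable $k$, Dahmani~\cite{Dahmani} showed that normal closures of $k$th powers of Dehn twists nevertheless have presentations whose relators are all commutators.

We make no assumption on supports, and we compute no commensurators. Nor can we replace the generators by multi-twists as in~\cite{KK}, since that would destroy normality. Instead we compare two separation properties. Stars of vertices separate the extension graph of a right-angled Artin group, as Kim and Koberda observed~\cite{KKext}. Balls do not separate the curve graph:

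\begin{thm}[Rafi--Schleimer~\cite{RS}, Proposition 4.1]\label{t:RS}
If $\xi(S)\ge2$, the complement of every ball in $\mC(S)$ spans a connected subgraph.
\end{thm}

The comparison shows that $\Gamma$ is disconnected. The stabilizer of a freely indecomposable noncyclic free factor of $N$ therefore contains no infinite normal subgroup of $\PMod(S)$. We then show that two commuting elements of $N$ with enough room between their supports would force it to contain one. Our way of producing elements with prescribed support is the commutator trick used in~\cite{BM}.

\section{Commensurated right-angled Artin subgroups}\label{s:comm}
In Sections~\ref{s:comm}--\ref{s:main}, we assume that $\xi(S)\ge2$ and that $N=A(\Gamma)$ is a nontrivial subgroup of $\Mod(S)$ whose commensurator $G$ contains $\PMod(S)$. Thus every $G$--conjugate of an element of $N$ has a power in $N$. Here and below, powers are nonzero. Recall that $N$ is torsion-free, and that an element of $N$ has the same centralizer in $N$ as its powers~\cite{Servatius}.

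\subsection{Subsurfaces}
A \emph{subsurface} is a component $W$ of the complement of a possibly empty multicurve. It may be a pair of pants, but it is never an annulus. We write $\partial W$ for the multicurve formed by the curves adjacent to $W$. One such curve may account for two ends of $W$. In $\Mod(W)$, all ends are treated as punctures. Subsurfaces are \emph{disjoint} if they are distinct components of the complement of one multicurve.

Let $\Tw(W)$ be the group generated by the twists about curves in $W\cup\partial W$. It consists of the elements of $\PMod(S)$ supported on the closure of $W$. Put
\[N_W=N\cap\Tw(W).\]
Suppose a power of $x\in\Mod(S)$ preserves $W$. We say that $x$ \emph{acts trivially} or \emph{nontrivially} on $W$ according to whether the restriction of this power has finite or infinite order in $\Mod(W)$. In the first case, a power of $x$ commutes with $\Tw(W)$. We call $W$ \emph{carrying} if $N_W\ne1$, and \emph{rich} if some element of $N$ acts nontrivially on $W$.

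We use standard properties of the canonical reduction system $\crs(x)$; see \cite{BLM,Ivanov}. It crosses no curve fixed by a power of $x$, and on each complementary component $x$ either acts trivially or has a pseudo-Anosov power. In particular, the systems of commuting elements do not cross. Also, if $x$ acts trivially on $W$, then no curve of $\crs(x)$ is interior to $W$.

\begin{lem}\label{l:rich}
If $W$ is rich, then $[N_W,N_W]$ contains two elements restricting to independent pseudo-Anosov maps of $W$. In particular, a mapping class that centralizes $[N_W,N_W]$ acts trivially on $W$.
\end{lem}
\begin{proof}
Choose $x\in N$ preserving $W$, and a curve $c\subset W$ with infinite $x$--orbit. For some $k>0$ we have $T_cx^kT_c^{-1}\in N$, and then $T_cT_{x^kc}^{-1}\in N_W$. So the image of $N_W$ in $\Mod(W)$ is infinite. It is commensurated by $\PMod(W)$, which preserves no multicurve and no pair of filling laminations. By Ivanov's classification of subgroups~\cite{Ivanov}, the image contains two independent pseudo-Anosov maps, and hence so does its commutator subgroup.
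\end{proof}

\begin{lem}\label{l:enlarge}
Let $Y$ be a carrying side of a bisection. Every subsurface $Y'$ properly containing $Y$ is rich.
\end{lem}
\begin{proof}
This is clear if $Y$ is rich. Otherwise, $N$ contains a nontrivial multi-twist about curves of $\partial Y$. The stabilizer of $Y$ in $\PMod(S)$ is transitive on the curves of $\partial Y$, and one of these curves is interior to $Y'$. So a conjugate of the multi-twist acts nontrivially on $Y'$.
\end{proof}

\begin{lem}\label{l:pants}
Let $R$ be a subsurface other than a pair of pants, and let $s$ and $w$ be distinct ends of $R$. There is a pair of pants $Q\subset R$ containing the end $s$ such that the rest of $R$ is a single subsurface containing the end $w$. If $R$ has a third end $e$, we can arrange that $Q$ contains $e$.
\end{lem}
\begin{proof}
If there is a third end $e$, cut along a curve enclosing $s$ and $e$. Otherwise $R$ has positive genus, and we cut along two nonseparating curves of $R$ that bound a pair of pants with $s$.
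\end{proof}

\subsection{An algebraic lemma}
Let $v$ be a vertex of $\Gamma$. The group $N$ is an HNN extension of $A(\Gamma\setminus v)$ in which the stable letter $v$ commutes with $L=A(\lk(v))$. Let $\mathcal T_v$ be the Bass--Serre tree. The element $v$ translates along a line $\ell$, and every edge of $\ell$ has stabilizer $L$. Note that
\begin{equation}\label{e:axis}
\text{a subtree containing points $p$ and $v^kp$, with $k\ne0$, contains an edge of $\ell$.}
\end{equation}
Note also that the centralizer of a hyperbolic element acts by translations on its axis.

\begin{lem}\label{l:vertex}
Let $v$ be a vertex of $\Gamma$.
\begin{enumerate}
\item The element $v$ does not act nontrivially on two disjoint subsurfaces.
\item Let $w$ be adjacent to $v$, and let $a\ne0$. If $v^aw^b$ acts trivially on a rich subsurface $W$, then so does $v$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) First suppose that $v^k$ normalizes a subgroup $M\le N$ whose elements are all elliptic in $\mathcal T_v$. For $m\in M$, the elements $m$ and $v^{-k}mv^k$ have a common fixed point $p$, because their product is elliptic. Then $m$ fixes $p$ and $v^kp$, so $m\in L$ by~\eqref{e:axis}. Thus $v$ centralizes $M$.

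Now let $v$ act nontrivially on disjoint subsurfaces $W_1$ and $W_2$. The groups $M_i=N_{W_i}$ commute with each other and are normalized by a power of $v$. If $M_1$ has no hyperbolic element, then $v$ centralizes $M_1$. If it has one, then $[M_2,M_2]$ fixes the axis of that element, so $v$ centralizes $[M_2,M_2]$. Both cases contradict Lemma~\ref{l:rich}.

(2) The element $v^aw^b$ is hyperbolic with axis $\ell$, and a power of it commutes with $N_W$. Hence $[N_W,N_W]\le L$, and Lemma~\ref{l:rich} applies.
\end{proof}

\subsection{Free factors}
Let $\mF$ be the set of $N$--conjugates of the groups $A(\Gamma_0)$, where $\Gamma_0$ is a component of $\Gamma$ with at least one edge. These are free factors of $N$. They are self-normalizing, and distinct ones intersect trivially. The centralizer of a nontrivial element of $P\in\mF$ lies in $P$, and a nontrivial element lying in no member of $\mF$ has cyclic centralizer.

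Let $P\in\mF$ and $g\in G$. The group $P$ is a directed union of finitely generated one-ended groups, so the same is true of $gPg^{-1}\cap N$. By the Kurosh theorem, this intersection lies in a unique member $g\cdot P$ of $\mF$. This defines an action of $G$ on $\mF$. Writing $H_P$ for the stabilizer of $P$, we have
\begin{equation}\label{e:mal}
gPg^{-1}\cap P\ne1\ \Longrightarrow\ g\in H_P,\qquad\text{and}\qquad N\cap H_P=P.
\end{equation}

\begin{lem}\label{l:disconn}
If $\Gamma$ has an edge, then $\Gamma$ is disconnected.
\end{lem}
\begin{proof}
Suppose that $\Gamma$ is connected. Let $\mG$ be the commutation graph on the nontrivial elements of $N$ with noncyclic centralizer in $N$. The conjugates of the vertices of $\Gamma$ span the extension graph, which is connected~\cite{KKext}. By the centralizer theorem~\cite{Servatius}, each vertex of $\mG$ lies in a conjugate of $A(\Lambda)$ for some nontrivial join $\Lambda\le\Gamma$. So $\mG$ is connected. The vertices of $\mG$ have nonempty canonical reduction systems, because pseudo-Anosov maps have virtually cyclic centralizers.

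Fix a vertex $v$ of $\Gamma$ and a curve $c\in\crs(v)$. We claim that there is a path $x_0,\dots,x_m$ in $\mG$ such that $x_m=vx_0v^{-1}$ and every curve of every $\crs(x_i)$ has distance more than two from $c$ in $\mC(S)$.

Let $c=c_1,\dots,c_q$ represent the $G$--orbits of curves. Choose a finite symmetric set $E\subset G$ containing generators of each $\Stab_G(c_i)$, and such that each ordered pair of adjacent curves is a translate of some $(c_i,ec_j)$ with $e\in E$. For each $e\in E$, choose a path in $\mG$ from $v$ to a power of $eve^{-1}$. Let $D$ bound the distances from the $c_i$ to the curves of $\crs(x)$, for all $x$ on these finitely many paths.

Take $g\in G$ with $d(c,gc)>D+3$. Since $vc\in\crs(v)$, we have $d(c,vgc)>D+2$. By Theorem~\ref{t:RS}, some path $\gamma$ from $gc$ to $vgc$ avoids the ball of radius $D+2$ about $c$. By the choice of $E$, there are elements $g=g_0,\dots,g_k=vg$ such that $e_j=g_j^{-1}g_{j+1}\in E$ and each $g_j$ takes some $c_i$ into $\gamma$. Conjugate the path chosen for $e_j$ by $g_j$, and replace its vertices by powers lying in $N$. Concatenating these paths proves the claim.

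Let $C_i\subset\mathcal T_v$ be the fixed tree or the axis of $x_i$. Consecutive $C_i$ meet, since consecutive $x_i$ commute, and $C_m=vC_0$. By~\eqref{e:axis}, some $C_i$ contains an edge of $\ell$. This edge is fixed by a nontrivial $y\in N$ commuting with $x_i$. Indeed, we can take $y=x_i$ if $x_i$ is elliptic. Otherwise, the noncyclic centralizer of $x_i$ acts on $C_i$ with nontrivial kernel. Now $y$ commutes with both $x_i$ and $v$. So $\crs(y)$ is nonempty and crosses neither $\crs(x_i)$ nor $c$, contrary to the claim.
\end{proof}

\begin{prop}\label{p:small}
For $P\in\mF$, the group $H_P$ contains no infinite normal subgroup of $\PMod(S)$.
\end{prop}
\begin{proof}
Let $K\le H_P$ be such a subgroup. As in Lemma~\ref{l:rich}, there are independent pseudo-Anosov maps $x\in N\cap\PMod(S)$ and $h\in K$. For suitable $k$, the commutator $hx^kh^{-1}x^{-k}$ is a nontrivial element of $N\cap K$. The group $N\cap K$ lies in $P$ and is normalized by $N\cap\PMod(S)$. So $N\cap\PMod(S)\le P$ by~\eqref{e:mal}. A free factor of finite index is the whole group, and hence $N=P$. This contradicts Lemma~\ref{l:disconn}.
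\end{proof}

\begin{lem}\label{l:nonsep}
The group $N$ contains no power of a twist about a nonseparating curve.
\end{lem}
\begin{proof}
Otherwise $N$ contains a power of $T_a$ for every nonseparating curve $a$. Each such $a$ is disjoint from another nonseparating curve, so this power lies in some $P_a\in\mF$. We have $g\cdot P_a=P_{ga}$, and $P_a=P_b$ whenever $a$ and $b$ are disjoint.

If $S$ is closed, the nonseparating curves span a connected subgraph of $\mC(S)$, and so $H_{P_a}=G$. If $S$ has a puncture, its point-pushing subgroup is generated by pushes along simple loops that cross $a$ at most once. Each of these takes $a$ to a curve not crossing $a$, and so lies in $H_{P_a}$. Both cases contradict Proposition~\ref{p:small}.
\end{proof}

\section{Subsurfaces overlapping in a pair of pants}
The results of this section do not involve $N$. The first is a form of the classical inductive step in generating mapping class groups by twists; compare \cite[Chapter 4]{FM} and the framed version in~\cite{CS}. In this lemma only, surfaces have boundary circles, which mapping classes fix pointwise.

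\begin{lem}\label{l:band}
Let $W'$ be obtained by attaching a band to a connected surface $W$ of positive genus. Let $d\subset W'$ be a simple closed curve formed by the core of the band and a nonseparating arc of $W$. Then $\PMod(W')$ is generated by $\PMod(W)$, the twist $T_d$, and the boundary twists of $W'$.
\end{lem}
\begin{proof}
Let $H$ be the group so generated. Cap one of the boundary circles of $W'$ running along the band by a disk, and call the result $\overline W$. By the Birman exact sequence, it suffices to show two things: $H$ surjects onto $\PMod(\overline W)$, and $H$ contains the pushes of the disk along all loops. Let $\Pi\le\pi_1(\overline W)$ be the group of loops whose pushes lie in $H$. It is $H$--invariant.

Suppose that the band is attached to a single boundary circle. Then $\overline W$ is $W$ with a collar added, so surjectivity is clear. The curve $d$ and a curve $d'\subset W$ bound a pair of pants with the capped circle. Considering $T_dT_{d'}^{-1}$, we see that $\Pi$ contains the loop given by $d\cap W$. So $\Pi$ contains all nonseparating simple loops of $W$ based on that boundary circle. These generate $\pi_1(W)$, as $W$ has positive genus.

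Suppose that the band joins two boundary circles $z_1$ and $z_2$. Then $\overline W$ has genus at least two, and $W$ is the complement of an annulus whose core $z$ crosses $d$ once. Surjectivity follows from the connectivity of the graph of nonseparating curves with edges for intersection number one \cite[Lemma 4.5 and the proof of Theorem 4.11]{FM}. Considering $T_{z_1}T_{z_2}^{-1}$, we see that $z\in\Pi$. Applying $T_d$ to $z$ shows that $\Pi$ contains the loop given by the arc $d\cap W$. Hence $\Pi$ contains the loops given by all simple arcs of $W$ with the same endpoints, since $\PMod(W)$ is transitive on these arcs. These loops and $z$ generate $\pi_1(\overline W)$.
\end{proof}

\begin{prop}\label{p:generate}
Suppose a multicurve cuts $S$ into three subsurfaces $Y,Q,Z$, and each of its curves is adjacent to two of them. Suppose that $Q$ is a pair of pants adjacent to both $Y$ and $Z$. Let $A=Y\cup Q$ and $B=Q\cup Z$, and let $H$ be generated by the stabilizers of $A$ and $B$ in $\PMod(S)$.
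\begin{enumerate}
\item If $Q$ contains a puncture, then $H$ contains the point-pushing subgroup of that puncture.
\item Otherwise $H=\PMod(S)$. If in addition $Y$ and $Z$ are not adjacent, then $\Tw(A)$ and $\Tw(B)$ generate $\PMod(S)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Fill in the puncture $\ast$ to get a surface $\overline S$. Let $s_0$ be the core of the resulting annulus, chosen to pass through $\ast$. Let $s_1,\dots,s_k$ be the curves common to $\partial Y$ and $\partial Z$. The curves $s_0,\dots,s_k$ cut $\overline S$ into two pieces $\overline Y$ and $\overline Z$. For $i\ge1$, choose paths $\alpha_i\subset\overline Y$ and $\beta_i\subset\overline Z$ from a point $p_i\in s_i$ to $\ast$. Then $\pi_1(\overline S,\ast)$ is generated by $\pi_1(\overline Y)$, $\pi_1(\overline Z)$ and the loops $\alpha_i^{-1}\beta_i$. Pushes along loops of the first two kinds lie in $\Tw(A)$ and $\Tw(B)$.

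Take an orientation-preserving homeomorphism of $\overline S$ that fixes its punctures, preserves both pieces, and takes $\ast$ to $p_i$. Following it by a drag along $\alpha_i$ gives an element of $\PMod(S)$ preserving $A$. Using $\beta_i$ instead gives one preserving $B$. These two elements differ by the push along $\alpha_i^{-1}\beta_i$.

(2) By symmetry, assume that $Q$ meets $Y$ along one curve $y$ and meets $Z$ along two curves $z_1,z_2$. Then $B$ has positive genus. Choose disjoint arcs $\beta_1,\dots,\beta_m$ in $Y$, each with at least one endpoint on $y$, that cut $Y$ into disks and once-punctured disks. We claim that each $\beta_j$ can be closed up by a nonseparating arc of $B$ to give a curve $d_j$ with $T_{d_j}\in H$.

If both endpoints of $\beta_j$ lie on $y$, use an arc of $Q$ separating $z_1$ from $z_2$. Then $T_{d_j}\in\Tw(A)$. Otherwise $\beta_j$ ends on a curve $s$ common to $\partial Y$ and $\partial Z$. Extend it across $Q$ to $z_1$, and close it up in $Z$. The resulting curve crosses two curves of the bisection $\partial A$ once each, and misses the rest. The stabilizer of $A$ is transitive on curves with this property. One such curve, crossing $z_1$ and $z_2$, lies in $B$. This proves the claim.

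Now attach neighborhoods of the $\beta_j$ to $B$ one at a time. At each stage the boundary circles lie in $Y\cup\partial Y$, so their twists lie in $\Tw(A)$. By Lemma~\ref{l:band} and induction, $H$ contains the image of the pure mapping class group of the final surface. The complement of that surface consists of disks and once-punctured disks, so $H=\PMod(S)$. If $Y$ and $Z$ are not adjacent, we have used only $\Tw(A)$ and $\Tw(B)$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}
Call a bisection \emph{active} if both of its sides are carrying.

\begin{prop}\label{p:nogap}
Let $\sigma$ be an active bisection, and let $W$ be a carrying subsurface contained in one of its sides. Then $\sigma\subset\partial W$.
\end{prop}
\begin{proof}
Call the sides $A$ and $Z$, with $W\subset A$, and suppose that $s\in\sigma$ does not belong to $\partial W$. Let $R\ne W$ be the component of $A\setminus\partial W$ adjacent to $s$. Like every component other than $W$, it is adjacent to $W$, say along $w$. Let $Q=R$ if $R$ is a pair of pants, and otherwise let $Q\subset R$ be given by Lemma~\ref{l:pants}. In either case, the rest of $A$ is a single subsurface $Y\supset W$. So $Y,Q,Z$ are as in Proposition~\ref{p:generate}. Put $B=Q\cup Z$.

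Since $Y$ and $Z$ are carrying, $A$ and $B$ are rich by Lemma~\ref{l:enlarge}. The nonabelian group $N_A$ commutes with $N_Z\ne1$, so both lie in some $P\in\mF$. The group $N_B$ commutes with the nontrivial subgroup $N_Y$ of $N_A$, so $N_B\le P$ as well. If $g\in\PMod(S)$ preserves $A$, then $gN_Ag^{-1}\cap N_A\neq1$, and so $g\in H_P$ by~\eqref{e:mal}. The same holds for $B$. By Proposition~\ref{p:generate}, the group $H_P$ contains $\PMod(S)$ or a point-pushing subgroup. This contradicts Proposition~\ref{p:small}.
\end{proof}

Next we attach an active bisection to each non-isolated vertex of $\Gamma$.

\begin{lem}\label{l:side}
Suppose a vertex $v$ of $\Gamma$ acts trivially on a rich component $Y$ of $S\setminus\crs(v)$. Then $Y$ is a side of an active bisection.
\end{lem}
\begin{proof}
Let $R_1,\dots,R_k$ be the complementary pieces of $Y$. Among them we count an annulus for each curve that is adjacent to $Y$ on both sides. Suppose $k\ge2$, and for $i=1,2$ choose $a_i\in\partial Y$ adjacent to $R_i$. If either curve accounts for two ends of $Y$, we may assume that $a_1$ does. By Lemma~\ref{l:pants}, we can cut $Y$ into subsurfaces $Y_1$ and $Y_2$ such that $Y_i$ contains all the ends corresponding to $a_i$. Gluing $Y_i$ to $R_i$ along $a_i$ gives disjoint subsurfaces $W_1$ and $W_2$, preserved by a power of $v$. Since $a_i\in\crs(v)$ is interior to $W_i$, the element $v$ acts nontrivially on both. This contradicts Lemma~\ref{l:vertex}(1).

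So $k=1$, and a power of $v$ is supported on $R_1$. By Lemma~\ref{l:nonsep}, the piece $R_1$ is not an annulus. Thus $\partial Y$ is a bisection whose sides $Y$ and $R_1$ are carrying.
\end{proof}

\begin{lem}\label{l:unique}
Suppose a power of a vertex $v$ of $\Gamma$ preserves an active bisection $\sigma$. Then $v$ acts trivially on some side of $\sigma$, and each such side is a component of $S\setminus\crs(v)$. Moreover, $\sigma$ is determined by $v$.
\end{lem}
\begin{proof}
By Lemma~\ref{l:vertex}(1), the element $v$ acts trivially on a side $V$. Then $V$ lies in a component $Y$ of $S\setminus\crs(v)$. Suppose $V\ne Y$, so that some $s\in\sigma$ is interior to $Y$. A power of $v$ fixes $s$, so $v$ acts trivially on $Y$. By Lemma~\ref{l:enlarge}, the subsurface $Y$ is rich. By Lemma~\ref{l:side}, its complement is a carrying subsurface. This subsurface lies in the other side of $\sigma$ and is not adjacent to $s$, contrary to Proposition~\ref{p:nogap}. So $V=Y$.

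Let $\sigma'$ be a second such bisection, with corresponding side $V'$. If $V=V'$, then $\sigma=\sigma'$. Otherwise $V$ and $V'$ are disjoint, and Proposition~\ref{p:nogap} gives $\sigma\subset\sigma'$ and $\sigma'\subset\sigma$.
\end{proof}

\begin{lem}\label{l:edge}
If $v$ and $w$ are adjacent in $\Gamma$, there is a side of an active bisection on which one of them acts trivially and the other acts nontrivially.
\end{lem}
\begin{proof}
We first find a subsurface $W$ on which a finite-index subgroup of $\form{v,w}\cong\Z^2$ acts with infinite cyclic image. If a power of $v$ or $w$ has a pseudo-Anosov component, let $W$ be its support. Otherwise, extend $\crs(v)\cup\crs(w)$ to a pants decomposition, delete a curve of $\crs(v)$, and let $W$ be the complementary component containing that curve.

The subsurface $W$ is rich, and some $v^aw^b\ne1$ acts trivially on it. We may assume that $a\ne0$. By Lemma~\ref{l:vertex}(2), the element $v$ acts trivially on $W$, and hence $w$ acts nontrivially. Let $Y$ be the component of $S\setminus\crs(v)$ containing $W$. Then $v$ acts trivially on $Y$. The element $w$ preserves $\crs(v)$, so it acts nontrivially on $Y$. Now apply Lemma~\ref{l:side}.
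\end{proof}

The group $N$ is the free product of the groups defined by the components of $\Gamma$. So Theorem~\ref{t:main} is a consequence of the following.

\begin{prop}\label{p:structure}
Each $P\in\mF$ is the stabilizer in $N$ of an active bisection. If $U$ and $V$ are the sides, then $P=F_U\times F_V\times C$, where:
\begin{enumerate}
\item $F_U$ is a nonabelian free group if $U$ is rich, and is trivial otherwise;
\item an element of $P$ acts trivially on $U$ if and only if its $F_U$--coordinate is trivial;
\item the same statements hold for $V$;
\item $C$ is trivial, or is generated by a conjugate of a vertex of $\Gamma$.
\end{enumerate}
At least two of the three factors are nontrivial. Conversely, every bisection with two rich sides arises from some $P\in\mF$ in this way.
\end{prop}
\begin{proof}
We may assume that $P=A(\Gamma_0)$ for a component $\Gamma_0$. By Lemmas~\ref{l:unique} and~\ref{l:edge}, all the vertices of $\Gamma_0$ determine the same active bisection $\sigma$. For each such vertex $v$, the active bisection $v\sigma$ is also preserved by a power of $v$, so $v\sigma=\sigma$. Thus $P$ preserves $\sigma$.

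Partition the vertices of $\Gamma_0$ into three classes, according to whether they act nontrivially on $U$, on $V$, or on neither. The vertices in these classes have powers in $\Tw(U)$, in $\Tw(V)$, and in both, respectively. So vertices in different classes have commuting powers, and are therefore adjacent. The same is true of two vertices in the third class. By Lemma~\ref{l:edge}, however, no class contains adjacent vertices. So the classes generate free groups $F_U$, $F_V$ and $C$, the last of rank at most one, and $P$ is their direct product. At least two classes are nonempty, since $\Gamma_0$ has an edge.

It follows that one side is rich and that a power of some vertex is supported on the other side. Since $N_U$ and $N_V$ are nontrivial and commute, both lie in $P$. The stabilizer of $\sigma$ in $N$ normalizes $N_UN_V$, so it equals $P$ by~\eqref{e:mal}.

If $U$ is not rich, then (1) and (2) are immediate. If $U$ is rich, an element of $P$ acts trivially on $U$ exactly when it centralizes $N_U$, by Lemma~\ref{l:rich}. In particular, $F_V\times C$ centralizes $N_U$. So the nonabelian group $N_U$ has nonabelian projection to $F_U$, and its centralizer in $P$ is exactly $F_V\times C$. This proves (1) and (2), and (3) follows by symmetry.

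Finally, suppose that both sides $U'$ and $V'$ of a bisection $\sigma'$ are rich. Then $N_{U'}$ and $N_{V'}$ lie in some $P\in\mF$, and so they preserve its bisection $\sigma$. Lemma~\ref{l:rich} forces $\sigma\subset\sigma'$. No proper subset of $\sigma'$ separates $S$, so $\sigma=\sigma'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:twists}]
If $X$ has no edges, the group is free for large $k$ by \cite[Theorem 1.1]{CMM}. Suppose that the group is a right-angled Artin group and that $a,b\in X$ are adjacent. By Lemma~\ref{l:nonsep}, both curves separate, so both are active bisections. The side of $b$ not containing $a$ then contradicts Proposition~\ref{p:nogap} for $\sigma=a$.
\end{proof}

\section{Closed surfaces}
\subsection{Finitely generated free normal subgroups}
We use three facts about automorphisms of a finitely generated free group $M$.
\begin{itemize}
\item The fixed subgroup of an automorphism is finitely generated~\cite{Gersten}.
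\item A finitely generated subgroup of $\Out(M)$ either contains a fully irreducible element, or virtually fixes the conjugacy class of a proper nontrivial free factor, provided that $M$ is nonabelian~\cite{HM}.
\item Fully irreducible elements have virtually cyclic centralizers~\cite{BFH}.
\end{itemize}

\begin{lem}\label{l:fg}
Let $\xi(R)\ge1$, and let $M$ be a nontrivial finitely generated free normal subgroup of $\PMod(R)$. Every pants decomposition of $R$ supports a nontrivial multi-twist in $M$.
\end{lem}
\begin{proof}
We induct on $\xi(R)$. If $\xi(R)=1$, then $\PMod(R)$ is virtually free, so $M$ has finite index and we are done. Let $\xi(R)\ge2$. In this proof, ``rich'' refers to $M$, to which the proof of Lemma~\ref{l:rich} applies unchanged.

Suppose that $W$ is a rich component of the complement of a multicurve $\tau$. Let $M_\tau$ be the subgroup of $M$ that preserves each curve of $\tau$ with its orientation. It has finite index in the subgroup fixed by conjugation by $\prod_{a\in\tau}T_a$, so it is finitely generated. Since $M$ is free and $M\cap\Tw(W)$ is nonabelian, no nontrivial element of $M$ acts trivially on $W$, and no other component of $R\setminus\tau$ is rich. So $M_\tau$ embeds as a normal subgroup of $\PMod(W)$. By induction, we obtain the following statement:
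\begin{quote}
$(\dagger)$ For each pants decomposition $\tau'$ of $W$, the multicurve $\tau\cup\tau'$ supports a nontrivial multi-twist in $M$.
\end{quote}

Next we show that $M$ has a nontrivial reducible element. Consider the group $\Z^2$ generated by two commuting twists. Choose a nontrivial free factor $M'$ of $M$, of least rank among those whose conjugacy class has finite orbit under this group. A finite-index subgroup of $\Z^2$ maps to $\Out(M')$, and the image is virtually cyclic by the facts above. So there are a nontrivial multi-twist $t$ and an element $m\in M$ such that $m^{-1}t$ commutes with a nontrivial $x\in M'$. If $x$ is pseudo-Anosov, then a power of $m^{-1}t$ lies in $\form{x}$, and so a power of $t$ lies in $M$. In either case, $M$ has a nontrivial reducible element $y$.

Take $a\in\crs(y)$. Either a power of $y$ is a power of $T_a$, or a component of $R\setminus a$ is rich and $(\dagger)$ applies. So some pants decomposition supports a nontrivial multi-twist in $M$. This property persists when one curve $b$ of the decomposition is replaced by another. Indeed, if $b$ is not in the support, the same multi-twist will do. If it is, then deleting $b$ creates a rich component, and $(\dagger)$ applies. The lemma follows from the connectivity of the pants graph~\cite{HT}.
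\end{proof}

\subsection{Proof of Theorem~\ref{t:closed}}
Let $S$ be closed of genus $g\ge4$, and let $N$ be a nontrivial normal right-angled Artin subgroup of $G=\Mod(S)$.

\begin{lem}\label{l:euler}
A carrying side $W$ of a bisection satisfies $\chi(W)\le-3$.
\end{lem}
\begin{proof}
Otherwise $W$ is a sphere with three or four holes, or a torus with one or two holes. As $g\ge4$, in each case the other side properly contains a translate $W'$ of $W$. Then $\partial W$ is active. Proposition~\ref{p:nogap} gives $\partial W\subset\partial W'$, and so $\partial W=\partial W'$. This is absurd.
\end{proof}

Theorem~\ref{t:closed} follows from Proposition~\ref{p:structure} and the next three lemmas. In them, $P=F_U\times F_V\times C$ is a member of $\mF$ with bisection $\sigma$.

\begin{lem}
The groups $F_U$ and $F_V$ are nontrivial. If $C\ne1$, then $g$ is even.
\end{lem}
\begin{proof}
We may assume that $C=\form{v}$ for a vertex $v$. Lemma~\ref{l:unique} gives $\crs(v)=\sigma$. Suppose that $\sigma$ has distinct curves $s$ and $w$. Applying Lemma~\ref{l:pants} to both sides, we find disjoint subsurfaces having $s$ and $w$ as interior curves. This contradicts Lemma~\ref{l:vertex}(1). So $\sigma$ is a separating curve. If its sides had different genera, the larger would properly contain a translate of the smaller, contrary to Proposition~\ref{p:nogap}. Hence $g$ is even and a mapping class interchanges the sides. In particular, both sides are rich.
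\end{proof}

\begin{lem}\label{l:mult}
The orbit $G\cdot P$ contains infinitely many $N$--conjugacy classes.
\end{lem}
\begin{proof}
Otherwise $G_0=N\Tw(U)\Tw(V)$ has finite index in $G$. The images of $\Tw(U)$ and $\Tw(V)$ commute and generate $G_0/N$, so both are normal in it. If $\sigma$ is disconnected, let $c=c'$ be one of its curves. If not, choose nonseparating curves $c\subset U$ and $c'\subset V$. In both cases $T_c\in\Tw(U)$ and $T_{c'}\in\Tw(V)$, so that
\[[T_c,T_{hc'}]\in N\qquad\text{for all }h\in G_0.\]
The curves $c$ and $c'$ are interior to a torus $W$ with at most two holes that is a side of a bisection. Choose $h\in G_0\cap\Tw(W)$ such that $hc'$ crosses $c$. The commutator shows that $W$ is carrying, contrary to Lemma~\ref{l:euler}.
\end{proof}

\begin{lem}
The groups $F_U$ and $F_V$ have infinite rank. If $N$ is free, it has infinite rank.
\end{lem}
\begin{proof}
Suppose that $N$ is free of finite rank. Take a pants decomposition whose dual graph is the prism over a $(g-1)$--gon. By Lemma~\ref{l:fg}, the four-holed sphere corresponding to some edge is rich. A symmetry of the prism, realized by a mapping class, takes this edge to a disjoint edge. So there are disjoint rich subsurfaces, which is impossible for a free group.

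Now suppose that $F_U$ has finite rank. By Proposition~\ref{p:structure}, the image of $P\cap\Tw(U)\Tw(V)$ in $\PMod(U)$ is an infinite, finitely generated, virtually free normal subgroup. Its intersection with a torsion-free normal subgroup of finite index is free. Apply Lemma~\ref{l:fg} to this intersection, lift the resulting element to $P$, and take a power of its $F_U$--coordinate. We obtain, for each pants decomposition $\tau$ of $U$, a multi-twist $t\in N$ supported on $\sigma\cup\tau$ whose support includes a curve of $\tau$. Deleting such a curve from $\tau$ creates a rich subsurface. So by Proposition~\ref{p:nogap},
\begin{quote}
$(\ddagger)$ if $a\in\tau$ is in the support of $t$, each curve of $\sigma$ bounds a pair of pants of $U\setminus\tau$ adjacent to $a$.
\end{quote}

Recall that $\chi(U)\le-3$. If $U$ is planar, then $\sigma$ has at least five curves, which contradicts $(\ddagger)$. If $U$ is not planar and $\sigma$ has at least three curves, choose $\tau$ so that they bound distinct pairs of pants. If $\sigma$ has two curves, then $U$ has genus at least two, and we choose $\tau$ so that they bound distinct nonadjacent pairs of pants. Again $(\ddagger)$ fails.

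So $\sigma$ is a single curve, and both sides have genus at least two. Choose $\tau$ so that $\sigma$ bounds a pair of pants $Q$ with two nonseparating curves $a$ and $b$. By $(\ddagger)$, we have $t=T_\sigma^kT_a^iT_b^j$, where we may assume that $i\ne0$. In $G/N$, the common image of $T_\sigma^{-k}$ and $T_a^iT_b^j$ commutes with the images of $\Tw(U)$ and $\Tw(Q\cup V)$. By Proposition~\ref{p:generate}(2), it is central. Applying Lemma~\ref{l:pants} to the two sides of $a\cup b$, we find a four-holed sphere $W$ that contains $a$ in its interior, misses $b$, and is a side of a bisection. If $c\subset W$ crosses $a$, then $[T_a^i,T_c]=[T_a^iT_b^j,T_c]$ is a nontrivial element of $N_W$. This contradicts Lemma~\ref{l:euler}. The case of $F_V$ is symmetric.
\end{proof}

\section{Proof of Theorem~\ref{t:dich}}
The idea is to replace the factors $F_\infty\times F_\infty$ in an example from~\cite{CMM} by kernels of maps to $\Z$, as in the groups of Stallings and Bieri.

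Let $\mK$ be the Johnson kernel, the subgroup of $\Mod(S)$ generated by the twists about separating curves. By Morita~\cite{Morita}, there is a homomorphism $d\colon\mK\to\Z$ with $d(T_c)=h(g-h)$ whenever $c$ bounds a subsurface of genus $h$. The formula shows that conjugation by an element of $\Mod^\pm(S)$ preserves $d$ up to sign.

Choose a bisection $\sigma$ with homeomorphic sides $U$ and $V$, having two curves if $g$ is odd and three if $g$ is even. Both sides have positive genus. No nontrivial multi-twist about $\sigma$ lies in $\mK$. For three curves, this follows from the action on homology. For two curves, one also uses the fact that a bounding pair map has infinite order modulo $\mK$~\cite{Johnson}. Choose curves $c,c'$ that bound one-holed tori in $U$ and together fill $U$. Then $f=T_c^2T_{c'}^{-1}$ lies in $\mK\cap\Tw(U)$, is pseudo-Anosov on $U$, and has $d(f)=g-1$.

Let $\rho$ be an orientation-reversing mapping class preserving $U$, and put $f'=\rho f\rho^{-1}$. Suppose first that some $\Mod(S)$--conjugate $f''$ of $f'$ has the same support and the same pair of laminations as $f$. The stretch factors agree, so $(f'')^m$ and $f^{\pm m}$ agree on $U$ for some $m>0$. They differ by a multi-twist about $\sigma$ lying in $\mK$, so they are equal. In this case put $\Phi=\{f\}$, and otherwise put $\Phi=\{f,f'\}$. For sufficiently divisible $k$, the normal closure $\widehat N$ in $\Mod(S)$ of the $k$th powers of the elements of $\Phi$ is then normal in $\Mod^\pm(S)$.

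By Euler characteristic, a translate of $U$ other than $U$ and $V$ is neither nested with nor disjoint from either side. In the terminology of~\cite{CMM}, the subsurface $U\sqcup V$ is $\Mod(S)$--overlapping, and it carries the independent family $\Phi$. Under these hypotheses, \cite[Theorem 1.1]{CMM} states that for sufficiently divisible $k$, the group $\widehat N$ is a free product of copies of $F_\infty\times F_\infty$. There are infinitely many copies by Lemma~\ref{l:mult}. Set
\[N=\widehat N\cap\ker d.\]
This group is normal in $\Mod^\pm(S)$, and it meets each of the copies nontrivially. By the Kurosh theorem, it is a free product of infinitely many nontrivial groups. Conjugating an arbitrary set of the other factors by a fixed nontrivial element of the first factor gives uncountably many automorphisms of $N$.

Suppose that a finite-index subgroup $N'\le N$ is a right-angled Artin group. It is commensurated by $\Mod(S)$. Let $f_V$ be a $\Mod(S)$--conjugate of $f$ supported on $V$. Then $x=f^qf_V^{-q}$ lies in $N'$ for some $q>0$, so $U$ and $V$ are rich for $N'$. By Proposition~\ref{p:structure}, we can write $x=x_Ux'$, where $x_U,x'\in N'$ commute, $x_U$ acts trivially on $V$, and $x'$ acts trivially on $U$. For some $j>0$, the element $x_U^{-j}f^{qj}$ is then a multi-twist about $\sigma$. It lies in $\mK$, so it is trivial. Hence $d(x_U^j)=qj(g-1)\ne0$, which contradicts $x_U\in N$.\qed

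\section{Remarks on ranks and multiplicities}\label{s:remarks}
The assertions about ranks in the conjecture of~\cite{CMM} cannot hold on every surface. The hyperelliptic involution of $S_{1,2}$ is central and interchanges the punctures. The two point-pushing subgroups therefore coincide, and they give a free normal subgroup of $\Mod(S_{1,2})$ of rank two.

We have not determined the ranks and multiplicities in Theorem~\ref{t:main} when $S$ has punctures or has genus at most three. For closed surfaces of higher genus, Theorem~\ref{t:closed} reduces the conjecture to a negative answer to the following question.

\begin{que}
Let $S$ be closed of genus at least four, and let $N=A(\Gamma)$ be a non-free normal subgroup of $\Mod(S)$. Can the number of isolated vertices of $\Gamma$ be finite and nonzero?
\end{que}

\end{document}
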